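\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ev}{\mathbb E_{\mathrm v}}
\newcommand{\Ee}{\mathbb E_{\mathrm e}}
\newcommand{\Ba}{\mathbb B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\divg}{\operatorname{div}}

\begin{document}
\title{Moreau--Yosida Penalization of Brownian Hard Spheres:\\ High-Dimensional Mean-Field Limits and Self-Consistent Boundary Reaction}
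\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the dynamical mean-field equation of Brownian hard spheres from the particle system. The spheres reflect off one another, start from the Gibbs measure, and fill a fraction $\vp d2^{-d}$ of a $d$-dimensional torus. As $d\to\infty$, the gap between two neighbours converges to a reflected Gaussian Volterra process whose memory kernel is $\vp$ times its own boundary density. This is the equation conjectured by Manacorda, Schehr and Zamponi as the hard-sphere case of the theory of Maimbourg, Kurchan and Zamponi. The result is unconditional for $\vp<\frac12\log\frac54$, and holds at any larger $\vp$ at which the Gibbs measure has Poisson void probabilities. The proof rests on a contact formula for the collision local times and a soft-to-hard estimate, both uniform in the dimension and the number of particles. A Girsanov cavity argument and time reversal identify the limit, and Gaussian interpolation shows that it is unique.
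\end{abstract}

\noindent\textbf{Keywords:} Moreau--Yosida penalization, hard spheres, dynamical mean-field theory, boundary reaction, reflected diffusion\par
\noindent\textbf{MSC Classification:} 60K35, 60J55, 60H20, 82C22, 82C31

\section{Introduction}

We consider Brownian spheres of unit diameter in a flat torus of dimension $d$, constrained not to overlap. Their centres solve
\begin{equation}\label{eq:sde}
 \dd x_i=\frac{\sqrt2}{d}\dd B_i+\frac1d\sum_{j\ne i}r_{ij}\dd L_{ij},
 \qquad r_{ij}:=x_i-x_j,
\end{equation}
where the local time $L_{ij}=L_{ji}$ increases only while spheres $i$ and $j$ touch. We observe the rescaled displacements and gaps
\[
 u_i(t):=d\,\bigl(x_i(t)-x_i(0)\bigr),\qquad h_{ij}:=\tfrac d2\bigl(|r_{ij}|^2-1\bigr)\ge0 .
\]

For smoothly interacting particles inside a fixed convex wall, Seo, Choi and Kim \cite{SCK} proved two facts about the quadratic Moreau--Yosida penalty. The penalty force converges to the boundary trace of the density, and the soft-to-hard limit commutes with the mean-field limit. In \eqref{eq:sde} the wall consists of the other particles. The feasible set is not convex, and the boundary reaction is the entire interaction. We show that both facts have counterparts here, and that they lead to a closed equation for the dynamics.

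The mean-field regime is $d\to\infty$ at packing fraction $\vp d2^{-d}$. Each sphere then touches of the order of $d$ others in unit time. Maimbourg, Kurchan and Zamponi \cite{MKZ} found the limiting dynamics of liquids in this regime by methods of theoretical physics. Their equations contain the derivative of the pair potential. Through a formal soft-to-hard limit, Manacorda, Schehr and Zamponi \cite[Eq.~(25)]{MSZ} arrived at the conjecture that Brownian hard spheres are described by
\begin{equation}\label{eq:msz}
\begin{gathered}
 \dot h(t)=2-\int_0^tM(t-s)\dot h(s)\dd s+\Xi(t),\qquad h\text{ reflected at }0,\\
 \E\,\Xi(t)\Xi(s)=4\delta(t-s)+2M(|t-s|),\qquad M(t)=\vp\,p(0,t\,|\,0).
\end{gathered}
\end{equation}
Here $\Xi$ is a centred Gaussian noise, and $p(0,t\,|\,0)$ is the density at the wall of the process started at the wall. (Their time variable is twice ours.) Thus \eqref{eq:msz} is a reflected McKean--Vlasov equation in which the boundary trace of the law sets both the friction and the noise.

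\paragraph{Contributions.}
\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item \emph{Dynamical mean-field limit.} Theorem~\ref{thm:main} gives the limit of the gaps, of a tagged sphere and of the pressure. It also shows that the limit equation has exactly one completely monotone solution. The only hypothesis is static: the void probabilities of the Gibbs measure are Poissonian.
\item \emph{The stationary hypothesis.} Theorem~\ref{thm:static} verifies this hypothesis for $\vp<\frac12\log\frac54$. We do not verify it for larger $\vp$. Doing so for every $\vp$ would determine the exponential order of the optimal packing density (Remark~\ref{rem:packing}).
\item \emph{The conjectured equation.} Corollary~\ref{cor:msz} puts the limit in the form \eqref{eq:msz}. This proves the conjecture in the range of~(ii), and reduces it to an equilibrium statement at all other densities.
\end{enumerate}

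\paragraph{Main ideas.}
A segment normal to one face of the feasible set meets another face after the gap has grown by about $d^{-1/2}$, so the usual trace argument is not uniform in $d$. We use instead a vector field that opens one contact and preserves all others. Its divergence is controlled by random signs. This gives bounds on the hard-core reaction, which compensate for the lack of convexity in a monotone comparison with a penalized scheme. In that scheme, the force along one edge is a predictable shift of the noise, and Girsanov's formula gives its effect. Time reversal of the hard-sphere system then closes the equation.

\paragraph{Related literature.}
The second-virial description of high-dimensional hard spheres goes back to Frisch, Rivier and Wyler \cite{FRW}. The equations of \cite{MKZ} were rederived by nonrigorous cavity arguments in \cite{Szamel,AMZ}; see also \cite{PUZ}. The idea of deleting one interaction and restoring it by linear response comes from these works. Rigorous mean-field equations with memory are known for spin glasses \cite{BG} and for flows with random data \cite{CCM}, where the forces are regular. Atar \cite{Atar} studies high-dimensional limits of reflected Brownian motion in the orthant. We know of no earlier rigorous derivation of \eqref{eq:msz}.

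Mutually reflecting balls were constructed by Saisho and Tanaka \cite{ST}. The monotone comparison of penalized and reflected paths in a convex set is classical \cite{Menaldi}. Our a priori bounds use the forward--backward martingales of Lyons and Zheng \cite{LZ}, and the uniqueness proof adapts the soft-maximum proof of the Sudakov--Fernique inequality \cite{Chatterjee}. Theorem~\ref{thm:static} rests on a spectral gap for birth--death dynamics due to Kondratiev, Kuna and Ohlerich \cite{KKO}, following \cite{BCDP}. G\"obel et al.\ \cite{GJMPPS} recently used that gap to prove uniqueness and mixing of Gibbs measures, including hard spheres.

\paragraph{Organization.}
Section~\ref{sec:setting} contains the definitions and results, and Section~\ref{sec:wp} treats uniqueness for the limit equation. The dynamical and stationary theorems are proved in Sections~\ref{sec:dyn} and~\ref{sec:stat}, and the corollary in Section~\ref{sec:cor}.

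\paragraph{Notation.}
$\Ba(x)$ is the open ball of radius one and $V$ its volume. We write $a_\pm=\max(\pm a,0)$, and $*$ for convolution on $[0,\infty)$. For vectors $(v_i)$ we put $v_{ij}:=v_i-v_j$ and $Q(v):=|v_{ij}|^2/2d$. The symbol $o(1)$ refers to $d\to\infty$ with all other parameters fixed. A quantity is \emph{negligible} if it is $O(d^{-n})$ for every $n$. Unless stated otherwise, constants depend only on $\vp$ and the time horizon $T$.

\section{Setting and main results}\label{sec:setting}

\subsection{Reflected and penalized dynamics}

Let $\mathbb T$ be a cubic $d$-dimensional torus of side at least $5$. The side may depend on $d$ in any way, so all limits are uniform in the volume. The vector $r_{ij}$ is the shortest representative of $x_i-x_j$, and $u_i$ is lifted continuously. The Gibbs measure with activity $z$ is the law of a Poisson process $\eta$ of intensity $z$, conditioned to have all distances at least one. Let $N=|\eta|$ and $\rho=\E N/|\mathbb T|$. The packing fraction is $2^{-d}\rho V$.

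Given $N$, we run the stationary reflecting Brownian motion on $\{h_{ij}\ge0\ \forall i\ne j\}$. This is the reversible diffusion associated with the closure of $d^{-2}\int|\nabla f|^2$ on smooth functions. The set has finite perimeter, so the process has the Skorokhod representation \eqref{eq:sde}, and the Revuz measure of $L_{ij}$ is $\delta_0(h_{ij})$ times the stationary law \cite{CFW,Fukushima}. The reversed path $x(t-\cdot)$ has the same law, with local times $L_{ij}(t)-L_{ij}(t-\cdot)$ \cite[Ch.~5]{FOT}. We denote its driving Brownian motions by $\hat B_i$.

Averages over spheres and over pairs are
\[
 \Ev F:=\frac1{\E N}\,\E\sum_iF_i,\qquad
 \Ee F:=\frac1{d\,\E N}\,\E\sum_{i\ne j}F_{ij}.
\]
The first is a probability and the second is not. For families of vectors, $\langle u,v\rangle:=d^{-1}\Ev[u_i\cdot v_i]$ and $\|u\|^2:=\langle u,u\rangle$. For functions of pairs, $\|\cdot\|_p$ is the norm of $L^p(\Ee)$. The mean square displacement is $\Delta_d(t):=\|u(t)\|^2$.

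The penalized dynamics is a truncated Euler scheme for the walls $(h_{ij})_-^2/2\lambda$. Let $r^0_{ij},h^0_{ij}$ be the initial values and $D:=\lfloor\log d\rfloor$. Fix a large constant $C_0$. Call $i$ \emph{regular} if, for each integer $1\le m\le D$, the matrix with rows $\{r^0_{ij}:h^0_{ij}\le m\}$ has at most $C_0e^md$ rows and squared operator norm at most $C_0e^m$. For a small step $\tau$ put
\[
 t_k=k\tau,\quad \lambda=\tau^{3/4},\quad H=\lceil|\log\tau|^{2/3}\rceil,\quad
 b_i^k=\sqrt2\bigl(B_i(t_{k+1})-B_i(t_k)\bigr).
\]
Let $\chi_{ij}=\min\{1,(H+1-h^0_{ij})_+\}$ if $i$ and $j$ are regular, and $\chi_{ij}=0$ otherwise. Starting from $v^0=0$, define
\begin{equation}\label{eq:scheme}
\begin{gathered}
 g^k_{ij}=h^0_{ij}+r^0_{ij}\cdot v^k_{ij}+\|v^k\|^2,\qquad
 f^k_{ij}=\lambda^{-1}\chi_{ij}\,(g^k_{ij}+\mu_k)_-,\\
 v_i^{k+1}=v_i^k+b_i^k+\tau\Bigl(\sum_jf^k_{ij}r^0_{ij}+p_kv_i^k\Bigr),\qquad p_k=\Ee f^k .
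\end{gathered}
\end{equation}
Here $\mu_k$ is the least nonnegative number for which the mean pressure $p_k$ is at most $2\vp$.

\subsection{Assumptions}

\begin{assumption}[Liquid state]\label{ass}
We have $\rho V/d\to\vp\in(0,\infty)$, and for every $n$ the quantity
\[
 \sup_{|\Lambda|\le d^nV}\bigl|\log\PP(\eta\cap\Lambda=\emptyset)+\rho|\Lambda|\bigr|
\]
is negligible, the supremum being over Borel sets $\Lambda\subset\mathbb T$.
\end{assumption}

\subsection{Solution concepts}

A \emph{response function} is a continuous, completely monotone $R$ on $[0,\infty)$ with $R(0)=1$. Given $R$, put $\Delta(t):=2\int_0^tR$, and let $w$ be the continuous centred Gaussian process with
\begin{equation}\label{eq:cov}
 \E\,w(t)w(s)=\Delta(t)+\Delta(s)-\Delta(|t-s|).
\end{equation}
For $a\ge0$, let $\PP_a$ be the law of the solution of
\begin{equation}\label{eq:limit}
 h(t)=a+\Delta(t)+w(t)+2\int_0^tR(t-s)\dd L(s),\qquad h\ge0,\qquad\int h\dd L=0,
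\end{equation}
where $L$ is continuous and nondecreasing with $L(0)=0$; see Lemma~\ref{lem:sk}.

\begin{definition}\label{def:sol}
A \emph{mean-field solution} at density $\vp$ is a response function such that
\begin{equation}\label{eq:self}
 R(t)=1-\vp\,\E_0\int_0^tR(t-s)\dd L(s),\qquad t\ge0 .
\end{equation}
\end{definition}

\subsection{Main results}

\begin{theorem}[Mean-field limit of Brownian hard spheres]\label{thm:main}
Under Assumption~\ref{ass} there is exactly one mean-field solution $R$ at density $\vp$, and for every $T$ the following hold as $d\to\infty$.
\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item \emph{Tagged sphere.} $\Delta_d\to\Delta$ uniformly on $[0,T]$. Under $\Ev$, $|u_i(t)|^2/d\to\Delta(t)$ in probability. For any deterministic unit vectors $\theta_d$, the process $\theta_d\cdot u_i$ converges in law in $C[0,T]$ to $w/\sqrt2$.
\item \emph{Gaps.} For every $a>0$ and every bounded continuous $\Psi$ on $C[0,T]$,
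\[
 \Ee\bigl[\Psi(h_{ij})\one_{\{h^0_{ij}\le a\}}\bigr]\longrightarrow\vp\int_0^ae^y\,\E_y\Psi(h)\dd y .
\]
\item \emph{Boundary reaction.} For $t\le T$, $d^{-1}\sum_jL_{ij}(t)\to\vp t$ in $L^1(\Ev)$. For small $\delta$,
\[
 \limsup_{d\to\infty}\Bigl\|L_{ij}(t)-\frac1\delta\int_0^t\one_{\{h_{ij}(s)<\delta\}}\dd s\Bigr\|_1\le C\sqrt\delta .
\]
\item \emph{Soft-to-hard limit.} For small $\tau$, $\ \limsup_d\max_{t_k\le T}\|u(t_k)-v^k\|^2\le C\lambda^{1/3}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Stationary void probabilities]\label{thm:static}
If $d^{-1}\log(zV)\to\vp$ with $0<\vp<\frac12\log\frac54$, then Assumption~\ref{ass} holds with this $\vp$.
\end{theorem}

\begin{corollary}[Memory kernel and boundary trace]\label{cor:msz}
Under Assumption~\ref{ass}, and in particular in the range of Theorem~\ref{thm:static}, there is a locally integrable, completely monotone $M$ with the following properties.
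\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item $\Delta+M*\Delta=2t$, and the limiting gap can be realized as the solution of
\begin{equation}\label{eq:gle}
 h(t)=a+2t-\bigl(M*(h-a)\bigr)(t)+2\beta(t)+Z(t)+2L(t).
\end{equation}
Here $\beta$ is a Brownian motion, and $Z$ is an independent centred Gaussian process with $\E Z(t)Z(s)=2\int_0^t\int_0^sM(|x-y|)\dd x\dd y$.
\item For every $t$,
\[
 \int_0^tM(s)\dd s=\vp\,\E_0L(t)=\vp\lim_{\delta\downarrow0}\frac1\delta\int_0^t\PP_0\bigl(h(s)<\delta\bigr)\dd s .
\]
\end{enumerate}
\end{corollary}

These are the equations \eqref{eq:msz}, integrated once in time.

\begin{remark}[The density range]\label{rem:packing}
Suppose that the conclusion of Theorem~\ref{thm:static} held for all $\vp$. At $zV=e^{\vp d}$, the logarithm of the partition function per unit volume, $\int_0^z\rho(z')\dd z'/z'$, would be $O(d^2)/V$. Placing at most one centre within $\eps$ of each point of a $(1+2\eps)$-separated set of density $\rho'$ bounds it below by $\rho'\log(1+zV\eps^d)$. Taking $\vp>\log(1/\eps)$ and then $\eps$ small, every packing would have density at most $2^{-d+o(d)}$. Whether this is true is an open problem.
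\end{remark}

\section{Well-posedness and uniqueness preliminaries}\label{sec:wp}

\begin{lemma}\label{lem:sk}
Let $R$ be a response function and $y$ a continuous path with $y(0)\ge0$. There is a unique continuous nondecreasing $F$ with $F(0)=0$ such that $h=y+R*\dd F$ is nonnegative and $\int h\dd F=0$. For two sets of data, with suprema over $[0,t]$,
\begin{equation}\label{eq:lip}
 \sup|F-\tilde F|\le R(t)^{-1}\bigl(\sup|y-\tilde y|+\tilde F(t)\sup|R-\tilde R|\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $k=-R'\ge0$, so that $R*\dd F=F-k*F$. By Skorokhod's lemma the problem is equivalent to
\begin{equation}\label{eq:fix}
 F(t)=\sup_{s\le t}\bigl(-y(s)+k*F(s)\bigr)_+ .
\end{equation}
The right side is a contraction on $C[0,t]$ with ratio $1-R(t)<1$. Since $(k-\tilde k)*\tilde F=(\tilde R-R)*\dd\tilde F$, this also gives \eqref{eq:lip}.
\end{proof}

\begin{proposition}\label{prop:unique}
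For every $\vp>0$ there is at most one mean-field solution.
\end{proposition}

\begin{proof}
Let $R,\tilde R$ be two solutions. Take $t$ so small that both exceed $\frac12$ on $[0,t]$, and put $\eps=\sup_{[0,t]}|R-\tilde R|$. The increments of $w$ have variance at most $4|s-s'|$, so $\E\sup_{[0,s]}|w|\le C\sqrt s$. By \eqref{eq:self} and \eqref{eq:fix}, both solutions satisfy
\begin{equation}\label{eq:apriori}
 1-R(s)\le\vp\,\E_0L(s)\le C\sqrt s,\qquad s\le t .
\end{equation}

\textbf{Step 1: changing the covariance.} We claim that replacing $w$ by $\tilde w$ in \eqref{eq:limit}, with $R$ and $\Delta$ kept fixed, changes $\E_0L(t)$ by at most $C\eps\sqrt t$.

Take the grid $s_b=bt/n$. Put $k_j=R(s_{j-1})-R(s_j)$ for $j\ge1$ and $k_j=0$ otherwise. For $X\in\mathbb R^{n+1}$ and $\alpha>0$ define
\[
 Y_b=X_b+\sum_{j<b}k_{b-j}F_j,\qquad F_b=\alpha^{-1}\log\sum_{c\le b}e^{\alpha Y_c}.
\]
With $X_b=-\Delta(s_b)-w(s_b)$, the contraction in \eqref{eq:fix} shows that $\E F_n\to2\E_0L(t)$ as $\alpha\to\infty$ and then $n\to\infty$. Writing $\pi_{bc}=e^{\alpha(Y_c-F_b)}$, we have
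\[
 \nabla^2F_b=\sum_{c\le b}\pi_{bc}\sum_{j<c}k_{c-j}\nabla^2F_j
 +\frac\alpha2\sum_{c,c'\le b}\pi_{bc}\pi_{bc'}(\nabla Y_c-\nabla Y_{c'})^{\otimes2}.
\]
By induction, $|\nabla F_b|_{\ell^1}\le2$, and $\nabla^2F_n$ is a nonnegative combination of matrices $x^{\otimes2}$ with $x=\nabla Y_c-\nabla Y_{c'}$.

Let $s=|s_c-s_{c'}|$ and write $x=e_c-e_{c'}+\nu$. Since $k_1\ge k_2\ge\cdots$, \eqref{eq:apriori} gives
\[
 |\nu|_{\ell^1}\le2\sum_j|k_{c-j}-k_{c'-j}|\le4(1-R(s))\le C\sqrt s .
\]
Let $\Sigma_\theta$, $0\le\theta\le1$, interpolate linearly between the covariances of $w$ and $\tilde w$. As quadratic forms, $\Sigma_\theta(e_c-e_{c'})\ge2s$ and $\Sigma_\theta(\nu)\le Cts$. Hence $\Sigma_\theta(x)\ge s$ if $t$ is small. By \eqref{eq:cov}, the kernel $\Sigma_1-\Sigma_0$ is $4\eps$-Lipschitz in each time variable and bounded by $6\eps t$. Therefore
\[
 |(\Sigma_1-\Sigma_0)(x)|\le C\eps s\le C\eps\,\Sigma_\theta(x).
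\]
Gaussian integration by parts, used twice, now yields
\[
 \Bigl|\frac{\dd}{\dd\theta}\E F_n\Bigr|
 \le C\eps\,\E\operatorname{tr}(\Sigma_\theta\nabla^2F_n)
 =C\eps\,\E\bigl[(X-\E X)\cdot\nabla F_n\bigr]\le C\eps\sqrt t .
\]
This proves the claim, and the same bound holds at earlier times.

\textbf{Step 2: contraction.} Put $K=\E_0L$ and define $\tilde K$ likewise. Step~1 and \eqref{eq:lip} give $\sup_{[0,t]}|K-\tilde K|\le C\eps\sqrt t$. By \eqref{eq:self},
\[
 \tilde R-R=\vp\,(R-\tilde R)*\dd K+\vp\,\tilde R*\dd(K-\tilde K).
\]
Integrating the last term by parts, we get $\eps\le C\eps\sqrt t$. Thus $R=\tilde R$ near zero. Completely monotone functions are analytic on $(0,\infty)$, so $R=\tilde R$ everywhere.
\end{proof}

Existence will come from the particle system.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:dyn}

We first describe the initial neighbourhood of a sphere and bound the hard-core dynamics. We then analyse the penalized scheme, compare the two systems, and pass to the limit. Negligible events are discarded whenever the variables concerned have moments bounded by powers of $d$. The local times are not known to have this property and are truncated in Lemma~\ref{lem:contact}.

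\subsection{Poisson trees}

We use the Georgii--Nguyen--Zessin formula. The correlation function at non-overlapping points $y_1,\dots,y_m$ is $z^m\PP(\eta\cap\bigcup_a\Ba(y_a)=\emptyset)$, and under the corresponding Palm measure the other points follow the Gibbs measure conditioned on this event. Assumption~\ref{ass} thus gives $z=\rho e^{\rho V}$ up to a negligible relative error. Also
\begin{equation}\label{eq:lens}
 |\Ba(y)\cap\Ba(y')|\le V\bigl(1-|y-y'|^2/4\bigr)_+^{d/2}.
\end{equation}
The pair correlation function is therefore $(1+o(1))\rho^2$, uniformly at distances at least one. It follows that
\begin{equation}\label{eq:gaplaw}
 \Ee[h_{ij}\in\dd h]=(\vp+o(1))e^h\dd h\ \text{ on }[0,D],\qquad \Ee L_{ij}(t)=(\vp+o(1))t .
\end{equation}

Join $i$ and $j$ if $h^0_{ij}\le D$, and mark the edge with $r^0_{ij}$. In the \emph{Poisson tree}, each vertex independently has children at the points of a Poisson process of intensity $\rho$ in the shell $S=\{1\le|r|^2\le1+2D/d\}$ around it.

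\begin{lemma}\label{lem:tree}
Fix a depth $n$. Up to a negligible error in total variation, the $n$-neighbourhood of $i$ under $\Ev$ is that of a Poisson tree. Under $\Ee$ given $r^0_{ij}$, uniformly in $r^0_{ij}\in S$, the $n$-neighbourhood of the edge consists of two independent Poisson trees joined by that edge.
\end{lemma}

\begin{proof}
Embed the tree in $\mathbb T$ one vertex at a time. Call it faithful if non-adjacent vertices have gap larger than $D$. Given a point at distance at least one from its parent, a new vertex has gap at most $D$ from that point only if its direction lies in a cap of angle $\pi/3+o(1)$. This has probability at most $0.9^d$. Outside a negligible event, the tree is therefore faithful and has polynomially many vertices.

A faithful tree with non-root vertices $y_1,\dots,y_m$, and with $m'$ vertices of depth less than $n$, has probability density $\rho^me^{-\rho m'|S|}$. Let $\Lambda_0$ be the union of the unit balls around the roots. Let $\Lambda$ be the union of the $m'$ shells and the balls $\Ba(y_a)$. The density of the same neighbourhood under the Palm measure is
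\[
 z^m\,\frac{\PP(\eta\cap(\Lambda\cup\Lambda_0)=\emptyset)}{\PP(\eta\cap\Lambda_0=\emptyset)} .
\]
Since $|\Lambda|\le m'|S|+mV$, this is at least $\rho^me^{-\rho m'|S|}$ up to a negligible relative error. A one-sided bound between probability densities gives the total variation bound.
\end{proof}

We use \cite[Thm.~4.6.1]{Vershynin} for $m$ independent uniform unit vectors. Their Gram matrix has norm at most $C(1+m/d)$ with probability at least $1-2e^{-d}$. If $m\le d$, it is within $C\sqrt{m/d}$ of the identity with probability at least $1-2e^{-m}$. Hence, for $C_0$ large, irregularity is negligible under both Palm measures. Regular vertices have degree at most $C_0d^2$. By double counting, a vertex property that fails with negligible probability then holds at all vertices within any fixed graph distance of the root, outside a negligible event.

\subsection{Time reversal}

Derivatives are taken in the variables $X_i=d\,x_i$. Thus $\nabla_ih_{ij}=r_{ij}$ and $\nabla_ir_{ij}=I/d$. Write $u_i=\sqrt2B_i+A_i$ with $A_i=\sum_j\int r_{ij}\dd L_{ij}$. Under time reversal the increments of $u$ change sign and those of $A$ do not.

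Let $W$ be a smooth $\mathbb R^d$-valued function of the configuration. The forward and backward Stratonovich integrals $\int W\circ\dd X_i$ over $[0,t]$ sum to zero. Converting them to It\^o form gives
\begin{equation}\label{eq:div}
 \sum_k\int_0^tW\cdot r_{ik}\dd L_{ik}
 =-\int_0^t\divg_iW\dd s-\frac1{\sqrt2}\Bigl(\int_0^tW\cdot\dd B_i+\int_0^t\hat W\cdot\dd\hat B_i\Bigr),
\end{equation}
where $\hat W$ is evaluated along the reversed path. Mollification extends \eqref{eq:div} to Lipschitz $W$.

Similarly, the increment of a Lipschitz function of the configuration is half the difference of its forward and backward martingale increments \cite{LZ}. In particular, $\sqrt2$ times an increment of $u_i$ is a difference of increments of $B_i$ and $\hat B_i$. Thus $\sup_{[0,T]}|u_i|/\sqrt d$ has bounded moments. For each fixed $\tau\le T$, outside a negligible event,
\begin{equation}\label{eq:mod}
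 |u_i(t)-u_i(s)|\le C\sqrt{\tau d}\qquad\text{whenever }|t-s|\le\tau .
\end{equation}

For $a\le D$, the martingales of $h_{ij}\wedge a$ have quadratic variation at most $5\int\one_{\{h_{ij}<a\}}\dd s$. The Burkholder and Jensen inequalities and \eqref{eq:gaplaw} give, for $p\ge2$,
\begin{equation}\label{eq:osc}
 \Ee\sup_{s\le t}\bigl|h_{ij}(s)\wedge a-h^0_{ij}\wedge a\bigr|^p\le Ce^a(Cpt)^{p/2}.
\end{equation}
Put $\mathcal V=\{\min_{[0,T]}h_{ij}\le1\}$ and $\bar h=h_{ij}\wedge D$. Optimizing in $p$ yields
\begin{equation}\label{eq:tail}
 \Ee\bigl[\mathcal V,\ \max\nolimits_{[0,T]}h_{ij}\ge a\bigr]\le Ce^{-ca^2},\qquad0\le a\le D .
\end{equation}
Using \eqref{eq:osc} with $a=1$ and $p=2,4$, together with \eqref{eq:tail} and H\"older's inequality, we also get
\begin{equation}\label{eq:hit}
 \bigl\|\bar h(t)\one_{\{h_{ij}\text{ vanishes somewhere in }[t,t+\tau]\}}\bigr\|_2\le C\sqrt\tau .
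\end{equation}

\begin{lemma}\label{lem:fdt}
$\Delta_d$ is a Bernstein function and $\Delta_d(t)=2t-\|A(t)\|^2$. For $s\le t$,
\begin{align}
 2\langle A(s),u(t)-u(s)\rangle&=\Delta_d(s)+\Delta_d(t-s)-\Delta_d(t),\label{eq:rev}\\
 \langle u(t),\sqrt2B(s)\rangle&=\Delta_d(t)-\Delta_d(t-s).\label{eq:fdt}
\end{align}
\end{lemma}

\begin{proof}
By parity, the increments of $u$ and $A$ over the same interval are orthogonal. This gives the formula for $\Delta_d$. Reversal of $[0,t]$ and the martingale property of $B$ give
\[
 \langle A(s),u(t)-u(s)\rangle=-\langle A(t)-A(t-s),u(t-s)\rangle=-\langle u(t)-u(t-s),u(t-s)\rangle .
\]
Polarization yields \eqref{eq:rev}, and \eqref{eq:fdt} follows from $\sqrt2B=u-A$.

Let $m(t)$ be the conditional mean of $u(t)$ given the initial configuration. Reversibility and the Markov property give $\Delta_d(s)+\Delta_d(t)-\Delta_d(s+t)=2\langle m(s),m(t)\rangle$. So $\Delta_d$ is continuous, nonnegative and negative definite on the semigroup $[0,\infty)$. Such functions are Bernstein functions \cite[Ch.~4]{SSV}.
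\end{proof}

\subsection{A dimension-free contact formula}

Put $\bar L_{ij}:=L_{ij}\one_{\{L_{ij}(T)\le d\}}$ and $O^\delta_{ij}(t):=\delta^{-1}\int_0^t\one_{\{h_{ij}<\delta\}}\dd s$.

\begin{lemma}\label{lem:contact}
For small $\delta$ and $\tau$, and times in $[0,T]$:
\begin{enumerate}[label=(\alph*),leftmargin=2.2em]
\item $\|L(T)-\bar L(T)\|_1$ is negligible, and $\|\bar L(T)\|_p\le C_p$ for $p\ge2$ and large $d$;
\item $\|\bar L(t)-O^\delta(t)\|_1\le C\sqrt\delta+o(1)$ and $\|\bar L(t)-O^\delta(t)\|_2\le C+o(1)$;
\item $\|\bar L(t+\tau)-\bar L(t)\|_2\le C\tau^{3/4}+o(1)$;
\item $d^{-1}\sum_jL_{ij}(t)\to\vp t$ in $L^1(\Ev)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i,j$ and abbreviate $r_k=r_{ik}$, $h_k=h_{ik}$. Let $\Gamma$ be the Gram matrix of $\{r_k:h_k<\delta\}$, and $J$ its off-diagonal part.

\textbf{Step 1: a cutoff.} Let $\zeta\in[0,1]$ be the product of two piecewise linear cutoffs. The first is a function of the $\lceil10\vp\delta d\rceil$-th smallest gap at $i$, equal to $0$ below $2\delta$ and to $1$ above $3\delta$. The second is a function of the norm of the matrix $(\omega_k\omega_l\,r_k\cdot r_l\one_{k\ne l})$, where $\omega_k=\min\{1,(2-h_k/\delta)_+\}$. It equals $1$ below $C_1\sqrt\delta$ and $0$ above $2C_1\sqrt\delta$.

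The Lipschitz constant of $\zeta$ is polynomial in $d$. Where $\zeta>0$, the matrix $\Gamma$ has at most $C\delta d$ rows and $\|J\|\le C\sqrt\delta\le\frac12$. If $C_1$ is large, Lemma~\ref{lem:tree} and the Gram matrix bound show that $\{\zeta\ne1\}$ is negligible given $r_j$, uniformly in $0\le h_j\le\delta$. Put $L^\delta=\int\zeta\dd L_{ij}$. By the Revuz formula, $\|L(T)-L^\delta(T)\|_1$ is negligible.

\textbf{Step 2: opening one contact.} Let $P$ be diagonal with entries $P_k=(1-h_k/\delta)_+$. For $h_j<\delta$ define
\[
 \Theta=(I+PJ)^{-1},\qquad a=\Theta Pe_j,\qquad c=e_j-Ja,\qquad W=\sum_ka_kr_k ,
\]
and put $W=0$ otherwise. Then $\zeta W$ is Lipschitz, $|\zeta W|\le C\one_{\{h_j<\delta\}}$, and $a=Pc$. If $h_k=0$, then $P_k=|r_k|=1$, and so
\begin{equation}\label{eq:tangent}
 r_k\cdot W=a_k+(Ja)_k=\one_{\{k=j\}} .
\end{equation}

Differentiate in $X_i$ in the direction $\xi$. We have $\partial P_l=-\delta^{-1}r_l\cdot\xi$ and, for $l\ne m$, $\partial J_{lm}=d^{-1}(r_l+r_m)\cdot\xi$. Also $\partial a=\Theta[(\partial P)c-P(\partial J)a]$. Consequently
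\[
 \divg_iW=\sum_la_l-\frac1\delta\sum_l(\Gamma\Theta)_{ll}\,c_l
 -\frac1d\sum_{l\ne m}P_l\bigl[(\Gamma\Theta)_{ll}+(\Gamma\Theta)_{ml}\bigr]a_m .
\]
Where $\zeta>0$, we have $\|\Gamma\Theta-I\|+|c-e_j|\le C\sqrt\delta$ and $|a|\le2$. The terms containing $(\Gamma\Theta)_{ml}$ sum to $O(d^{-1/2})$. Hence
\[
 \divg_iW=-\delta^{-1}+O(\delta^{-1/2})+\sum_{l\ne j}\gamma_l,\qquad
 \gamma_l=\Bigl(1-\frac1d\sum_{m\ne l}P_m(\Gamma\Theta)_{mm}\Bigr)a_l-\frac{(\Gamma\Theta)_{ll}}\delta\,c_l ,
\]
and $\sum_{l\ne j}\gamma_l^2\le C/\delta$.

Replacing $r_l$ by $-r_l$, for one $l\ne j$, conjugates $\Gamma$, $J$ and $\Theta$ by a diagonal sign matrix. It changes the sign of $\gamma_l$ and preserves $\zeta$ and all other $\gamma_m$. The Poisson law of the neighbours is invariant under these flips. Put $\mathcal R=\divg_i(\zeta W)+\delta^{-1}\one_{\{h_j<\delta\}}$. It is polynomially bounded and vanishes outside a set of $\Ee$-measure $O(\delta)$. Khintchine's inequality and Lemma~\ref{lem:tree} give
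\[
 \|\mathcal R\|_p\le C_p\delta^{1/p-1/2}+o(1),\qquad p\ge1 .
\]

\textbf{Step 3: conclusion.} Apply \eqref{eq:div} to $\zeta W$. By \eqref{eq:tangent}, the left side is $L^\delta(t)$. Thus, for $p\ge2$,
\begin{equation}\label{eq:LO}
 \|L^\delta(t)-O^\delta(t)\|_p\le C_p\bigl(t\,\delta^{1/p-1/2}+t^{1/2}\delta^{1/p}\bigr)+o(1),
 \qquad\|O^\delta(t)\|_p\le Ct\,\delta^{1/p-1}.
\end{equation}
The martingales vanish off $\mathcal V$, which has bounded measure. So $\|L^\delta(t)-O^\delta(t)\|_1\le C\sqrt\delta+o(1)$.

If $L(T)>d$, then $L^\delta(T)>d/2$ or $L(T)-L^\delta(T)>d/2$. This event therefore has negligible measure and negligible $L$-mass. Moreover, $\bar L-L^\delta$ is negligible in every $L^p$, since on the complement it is at most $\min(d,L-L^\delta)$. This proves (a) and (b). Part (c) follows from \eqref{eq:LO} and stationarity, with $p=2$, $t=\tau$ and $\delta=\sqrt\tau$.

By Lemma~\ref{lem:tree} and \eqref{eq:gaplaw}, $(d\delta)^{-1}\#\{j:h_{ij}<\delta\}\to\vp(e^\delta-1)/\delta$ in $L^1(\Ev)$. Integrating in time, using (b) and letting $\delta\to0$ gives (d).
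\end{proof}

This proves Theorem~\ref{thm:main}(iii).

\subsection{Mean-field limit of the penalized scheme}

In this subsection $\tau$ is fixed and constants may depend on it. Define
\[
 S_{kl}:=\frac{\langle v^k,b^l\rangle}{2\tau},\qquad
 w^k_{ij}:=r^0_{ij}\cdot v^k_{ij}-2\tau\sum_{l<k}S_{kl}f^l_{ij}.
\]

\begin{lemma}\label{lem:soft}
For $t_k,t_l\le T$, as $d\to\infty$:
\begin{enumerate}[label=(\alph*),leftmargin=2.2em]
\item $\mu_k$ and all moments of $|v_i^k|/\sqrt d$ and of $g^k_{ij}\one_{\{\chi_{ij}>0\}}$ are bounded.
\item Each of $d^{-1}v^k_i\cdot v_i^l$, $d^{-1}v_i^k\cdot b_i^l$ and $d^{-1}\sum_jf^k_{ij}$ differs from its mean by $o(1)$ in probability. Moreover,
\[
 \bigl\|(Q(v^k)-\|v^k\|^2)\one_{\{\chi_{ij}>0\}}\bigr\|_2\to0,\qquad
 \Bigl\|\frac1d\sum_jf^k_{ij}v_j^k\Bigr\|\to0 .
\]
\item On $\{h^0_{ij}\le H\}$, the $\Ee$-law of $(h^0_{ij},(w^k_{ij})_k)$ is at bounded-Lipschitz distance $o(1)$ from the product of $\vp e^h\dd h$ and the centred Gaussian law with covariance $2\langle v^k,v^l\rangle$.
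\end{enumerate}
\end{lemma}

\begin{proof}
The vector $v_i^k$ depends only on the $(k+1)$-neighbourhood of $i$ and has polynomially bounded moments. By Lemma~\ref{lem:tree} we may work on Poisson trees and drop the regularity condition from $\chi_{ij}$. Outside a negligible event all vertices involved are regular. One step of \eqref{eq:scheme} is then $C$-Lipschitz for the unnormalized norm $(\sum_i|v_i|^2)^{1/2}$.

\textbf{Step 1: deleting an edge.} On the tree rooted at the edge $ij$, let $\check v$ be the scheme without that edge, with the same deterministic constants. The histories $\check v_i$ and $\check v_j$ are rotation invariant, and independent of each other and of $r^0_{ij}$. Each is distributed as the history of the root of a Poisson tree. The Lipschitz property gives
\begin{equation}\label{eq:cav}
 |v_i^k-\check v_i^k|+|v_j^k-\check v_j^k|\le C\sum_{l<k}f^l_{ij}.
\end{equation}
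Suppose that $|v^l_i|/\sqrt d$ has bounded moments for $l\le k$. Then so does $r^0_{ij}\cdot\check v^l_{ij}$, and \eqref{eq:cav} gives $|g^k_{ij}|\le C(1+\max_{l\le k}|r^0_{ij}\cdot\check v^l_{ij}|)$. This bounds the moments of $g^k$ and $f^k$, and hence $\mu_k$. By regularity,
\[
 |v_i^{k+1}|\le C|v_i^k|+|b_i^k|+C\Bigl(\sum_j(f^k_{ij})^2\Bigr)^{1/2},
\]
and the sum has $O(d)$ terms. Part (a) follows by induction.

\textbf{Step 2: concentration.} Order the children of each vertex by their gaps. The $m$-th gap is a $C$-Lipschitz function of $(E_1+\dots+E_m)/d$, with independent standard exponentials $E_a$, and only $O(d)$ children matter. Let $\omega$ collect these exponentials, the edge directions multiplied by $\sqrt d$, and the noise increments. Its law is a product measure with bounded Poincar\'e constant. The families $(h^0_{ij})$ and $(\sqrt d\,r^0_{ij})$ are $C$-Lipschitz functions of $\omega$ in $\ell^2$.

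Put $\gamma=1/20$. Let $\Omega_0$ be the set on which all vertices entering the computation at the root are regular, and all values entering it obey $|g|\le d^\gamma$ and $|v|,|b|\le d^{1/2+\gamma}$. By (a), its complement is negligible. Compare two points $\omega,\omega'\in\Omega_0$. Changing the directions changes $g_{ij}$ by at most $Cd^{1/2+\gamma}|r_{ij}-r_{ij}'|$. With $f$ held fixed, it changes the force on $i$ by at most $Cd^{1/2+\gamma}(\sum_j|r_{ij}-r'_{ij}|^2)^{1/2}$. Changing a gap changes $f_{ij}$ by at most $Cd^\gamma|h_{ij}-h'_{ij}|$. By induction on $k$, the values $v^k$ and $f^k$ entering the computation differ in $\ell^2$ by at most $Cd^\gamma|\omega-\omega'|$.

The three quantities in (b) are therefore $Cd^{2\gamma-1/2}$-Lipschitz on $\Omega_0$. Extend them with the same constant and apply the Poincar\'e inequality. Together with (a), this proves their concentration.

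By \eqref{eq:cav} and the independence in Step~1, $d^{-1}v_i^k\cdot v_j^k\to0$ on an edge. This gives the statement on $Q(v^k)$. For the children $j$ of the root, the vectors $\check v_j^k$ computed in their own subtrees are independent and rotation invariant. Outside a negligible event, their pairwise products are at most $d^{1/2+3\gamma}$ in absolute value. With \eqref{eq:cav}, this gives $|d^{-1}\sum_jf^k_{ij}v^k_j|^2\le Cd^{1/2+5\gamma}=o(d)$.

\textbf{Step 3: restoring the edge.} Condition on $r=r^0_{ij}$. The full scheme is the scheme without the edge, driven at $i$ and $j$ by
\[
 \tilde b_i^l=b_i^l+\tau f^l_{ij}r,\qquad\tilde b_j^l=b_j^l-\tau f^l_{ij}r .
\]
Put $y^k=r\cdot v^k_{ij}$ and $\beta^l=r\cdot\tilde b^l_{ij}$. The shift is predictable, and $f^l=f^l_{ij}$ is a continuous function of $y^l$. Let $\mathbb Q$ be the measure under which $\tilde b$ is unshifted noise. With respect to $\mathbb Q$, the true law has density
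\begin{equation}\label{eq:girs}
 \exp\sum_l\Bigl(\tfrac12f^l\beta^l-\tfrac\tau2|r|^2(f^l)^2\Bigr).
\end{equation}

Pass to a subsequence along which all deterministic constants converge. By rotation invariance and (b), under $\mathbb Q$ the pair $(y,\beta)$ converges to a centred Gaussian vector. In this limit the $\beta^l$ are independent with variance $4\tau$, and $y$ has covariance $2\lim\langle v^k,v^l\rangle$. Moreover, $y^k=\xi^k+\sum_{l<k}S_{kl}\beta^l$ with $\xi$ independent of $\beta$.

The limit of \eqref{eq:girs} has mean one given $\xi$, as successive Gaussian integrations show. The densities are thus uniformly integrable, and the true law converges to the tilted Gaussian law. Under that law, $(\xi,(\beta^l-2\tau f^l)_l)$ is distributed as $(\xi,\beta)$ was before the tilt. Since $w^k=\xi^k+\sum_{l<k}S_{kl}(\beta^l-2\tau f^l)$, part (c) follows.
\end{proof}

\subsection{Uniform soft-to-hard estimate}

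\begin{proposition}\label{prop:compare}
Put $u^k=u(t_k)$ and $e^k=u^k-v^k$. For small $\tau$,
\[
 \limsup_{d\to\infty}\Bigl(\max_{t_k\le T}\|e^k\|^2+\tau\sum_{t_{k+1}\le T}\Ee\bigl[f^k_{ij}h_{ij}(t_k)\bigr]\Bigr)\le C\tau^{1/4},
 \qquad\limsup_{d\to\infty}\|A(\tau)\|^2\le\tau^{5/4}.
\]
\end{proposition}

\begin{proof}
Let $\kappa=C_0e^{H+1}$, which grows more slowly than any power of $1/\tau$. Define
\[
 \ell^k_{ij}=\tau^{-1}\bigl(\bar L_{ij}(t_{k+1})-\bar L_{ij}(t_k)\bigr)\one_{\{\chi_{ij}=1\}} .
\]
We omit the index $k$ when it is fixed, and put
\[
 F^u_i=\sum_j\ell_{ij}\Bigl(r^0_{ij}+\frac{u_{ij}}d\Bigr),\qquad
 F^v_i=\sum_jf_{ij}\Bigl(r^0_{ij}+\frac{v_{ij}}d\Bigr).
\]
Lemma~\ref{lem:contact}(c) gives $\|\ell\|_2\le C\tau^{-1/4}+o(1)$. By Lemma~\ref{lem:soft}, $F^v$ differs from the force in \eqref{eq:scheme} by $o(1)$ in norm.

\textbf{Step 1: the reflected system on the grid.} Define $\eps^k$ by $u^{k+1}=u^k+b^k+\tau F^u+\eps^k$. Outside a negligible event, sphere $i$ collides only with its graph neighbours, $L_{ij}=\bar L_{ij}$ for all $j$, and $i$ and its neighbours are regular and satisfy \eqref{eq:mod}. Then $\eps^k_i$ has two parts.

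The first comes from freezing $r_{ij}$ during the step. By \eqref{eq:mod}, its length is at most $C\tau^{3/2}d^{-1/2}\sum_j\ell_{ij}$. Its norm is therefore at most $C\tau^{3/2}\kappa^{1/2}\|\ell\|_2$.

The second comes from collisions with $m<h^0_{ij}\le m+1$, where $H\le m<D$. By regularity, Lemma~\ref{lem:contact}(a) and \eqref{eq:tail}, its norm is at most
\[
 \sum_{H\le m<D}Ce^{m/2}\bigl\|\bar L(T)\one_{\{h^0_{ij}>m\}}\bigr\|_2\le Ce^{-cH^2}.
\]
This is smaller than any power of $\tau$. Using regularity again for the forces, we obtain, up to $o(1)$,
\begin{equation}\label{eq:forces}
 \|\eps^k\|^2\le C\kappa\tau^{5/2},\qquad\|F^u\|^2\le C\kappa\|\ell\|_2^2,\qquad
 \|F^v\|^2\le2\kappa\|f\|_2^2+C(1+\|e\|^2).
\end{equation}
The case $k=0$ gives the bound on $A(\tau)$.

\textbf{Step 2: monotonicity.} Put $G(v)=h^0_{ij}+r^0_{ij}\cdot v_{ij}+Q(v)$. Since $G$ is quadratic and $\ell,f$ are symmetric in $i,j$,
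\begin{equation}\label{eq:mono}
 2\langle e,F^u-F^v\rangle=\Ee\bigl[(\ell-f)(G(u)-G(v))\bigr]+\Ee\bigl[(\ell+f)Q(e)\bigr].
\end{equation}
The last term is the price of nonconvexity. We have $Q(e)\le(|e_i|^2+|e_j|^2)/d$. By Lemmas~\ref{lem:contact}(d) and~\ref{lem:soft}(b), $d^{-1}\sum_j(\ell_{ij}+f_{ij})\le3\vp+o(1)$ in probability, and this variable has bounded moments for fixed $\tau$. The last term is thus at most $6\vp\|e\|^2+o(1)$.

In the first term we may replace $G(u)$ by $h_{ij}(t_k)$ and, by Lemma~\ref{lem:soft}(b), $G(v)$ by $g$. By \eqref{eq:tail} and \eqref{eq:hit}, $\Ee[\ell h_{ij}(t_k)]\le C\tau^{1/4}+o(1)$. Since $\chi_{ij}=1$ wherever $\ell\ne0$, the definition of $f$ gives
\[
 -(\ell-f)g\le\lambda\ell f-\lambda f^2+\mu_k(\ell-f).
\]
If $\mu_k>0$, then $\Ee f=2\vp$, which exceeds $\Ee\ell$ for large $d$ by \eqref{eq:gaplaw}. So $\mu_k\Ee[\ell-f]\le0$. As $\lambda\|\ell\|_2^2\le C\tau^{1/4}+o(1)$, we conclude that
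\[
 2\langle e,F^u-F^v\rangle\le6\vp\|e\|^2-\Ee[fh_{ij}(t_k)]-\tfrac\lambda2\|f\|_2^2+C\tau^{1/4}+o(1).
\]

\textbf{Step 3: summation.} We have
\[
 \|e^{k+1}\|^2\le(1+\tau)\|e^k+\tau(F^u-F^v)\|^2+2\tau^{-1}\|\eps^k\|^2+o(1).
\]
Insert \eqref{eq:forces} and Step~2. Since $\tau\kappa/\lambda\to0$ as $\tau\to0$, the terms in $\|f\|_2^2$ have a negative sum. Hence
\[
 \|e^{k+1}\|^2+\tau\,\Ee[f^kh_{ij}(t_k)]\le(1+C\tau)\|e^k\|^2+C\tau^{5/4}+o(1).
\]
The discrete Gr\"onwall lemma completes the proof.
\end{proof}

Since $\tau^{1/4}=\lambda^{1/3}$, this proves Theorem~\ref{thm:main}(iv).

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts (i)--(ii)]
By Lemma~\ref{lem:fdt}, the $\Delta_d$ are $2$-Lipschitz Bernstein functions. Take a subsequence along which they converge locally uniformly to a Bernstein function $\Delta$. Proposition~\ref{prop:compare} gives $\Delta'(0)=2$, so $R:=\Delta'/2$ is a response function. We prove (i), (ii) and \eqref{eq:self} for this $R$. Proposition~\ref{prop:unique} then gives convergence of the whole sequence. We use steps $\tau=2^{-n}T$.

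\textbf{Step 1: the tagged sphere.} Lemma~\ref{lem:soft}(b) and Proposition~\ref{prop:compare} imply that $|u_i(t)|^2/d\to\Delta(t)$ in probability. They also give $Q(u(t))\to\Delta(t)$ in measure on each set $\{h^0_{ij}\le a\}$. Both hold first at dyadic times and then, by \eqref{eq:mod}, at all times. Stationarity, \eqref{eq:tail} and \eqref{eq:mod} improve the second statement to
\begin{equation}\label{eq:Q}
 \sup_{s\le t\le T}\bigl|Q(u(t)-u(s))-\Delta(t-s)\bigr|\longrightarrow0\quad\text{in measure on }\mathcal V .
\end{equation}

By rotation invariance of the tree and Lemma~\ref{lem:soft}(b), $(\theta_d\cdot v_i^k)_k$ is asymptotically Gaussian with covariance $\langle v^k,v^l\rangle$. The model is invariant under signed permutations of coordinates, so $\Ev(\theta_d\cdot e_i^k)^2=\|e^k\|^2$. Tightness follows from the representation of $u_i$ by $B_i$ and $\hat B_i$. This proves (i).

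\textbf{Step 2: the gap.} Put $\bar R_{kl}=\tau^{-1}\int_{t_l}^{t_{l+1}}R(t_k-s)\dd s$. By \eqref{eq:fdt}, $\langle u^k,b^l\rangle\to2\tau\bar R_{kl}$. The $b^l$ are orthogonal, so Bessel's inequality gives
\[
 2\tau\sum_{l<k}(S_{kl}-\bar R_{kl})^2\le\|e^k\|^2+o(1).
\]
These coefficients are deterministic and $\Ee f^l\le2\vp$. Replacing $S$ by $\bar R$ in the definition of $w^k$ therefore costs $C\tau^{1/8}+o(1)$ in $L^1(\Ee)$.

Fix $a$ and restrict $\Ee$ to $\{h^0_{ij}\le a\}$. By regularity, $r^0_{ij}\cdot e^k_{ij}$ has $L^2$ norm at most $C_a\|e^k\|+o(1)$ there. Define $\dd L^\tau=f^l_{ij}\dd s$ on $[t_l,t_{l+1})$. Then
\[
 h_{ij}(t_k)=h^0_{ij}+\Delta(t_k)+w^k_{ij}+2\int_0^{t_k}R(t_k-s)\dd L^\tau(s)
\]
up to an error of $L^1$ norm $C_a\tau^{1/8}+o(1)$.

Let $\tau\to0$ sufficiently slowly as $d\to\infty$. The paths $h_{ij}$ are tight by \eqref{eq:osc}. The measures $\dd L^\tau$ are tight because $\Ee\dd L^\tau\le2\vp\dd s$. Let $(h,L)$ be a limit in law. The same bound shows that $\dd L$ has no atom at any fixed time, and Proposition~\ref{prop:compare} gives $\int h\dd L=0$. Consider the right-continuous process
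\[
 h(t)-h(0)-\Delta(t)-2\int_{[0,t]}R(t-s)\dd L(s).
\]
By Lemma~\ref{lem:soft}(c), at dyadic times it is centred Gaussian with covariance \eqref{eq:cov} and independent of $h(0)$. It is therefore continuous, and so is $L$. Thus $(h,L)$ solves \eqref{eq:limit}, and Lemma~\ref{lem:sk} identifies its law. This proves (ii).

\textbf{Step 3: self-consistency.} We compute the left side of \eqref{eq:rev} from the collisions. First restrict to $\sup|u_i|\le C\sqrt d$, at negligible cost. By Lemma~\ref{lem:contact}(a) and \eqref{eq:tail}, we may then keep only the symmetric set $\mathcal O$ of pairs with $L_{ij}=\bar L_{ij}$, $\max h_{ij}<D$ and $\sup|u_i|,\sup|u_j|\le C\sqrt d$. This gives
\[
 2\langle A(s),u(t)-u(s)\rangle=\Ee\Bigl[\one_{\mathcal O}\int_0^sr_{ij}(\sigma)\cdot\bigl(u_{ij}(t)-u_{ij}(s)\bigr)\dd\bar L(\sigma)\Bigr]+o(1).
\]
On $\mathcal O$ the integrand equals
\[
 \bar h(t)-\bar h(s)-Q(u(t)-u(\sigma))+Q(u(s)-u(\sigma)).
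\]
By \eqref{eq:Q}, Lemma~\ref{lem:contact}(a) and \eqref{eq:gaplaw}, the last two terms contribute $-\vp\int_0^s[\Delta(t-\sigma)-\Delta(s-\sigma)]\dd\sigma$ in the limit.

The first two contribute $\Ee[(\bar h(t)-\bar h(s))\bar L(s)]+o(1)$. By Lemma~\ref{lem:contact}(b), $\|\bar L(s)-O^\delta(s)\|_{4/3}\le C\delta^{1/4}+o(1)$. By \eqref{eq:tail}, $\bar h\one_{\mathcal V}$ is bounded in $L^4$. So we may replace $\bar L(s)$ by $O^\delta(s)$ at a cost $C\delta^{1/4}+o(1)$. Stationarity turns the result into
\[
 \int_0^s\frac1\delta\,\Ee\Bigl[\one_{\{h^0_{ij}<\delta\}}\bigl(\bar h(t-\sigma)-\bar h(s-\sigma)\bigr)\Bigr]\dd\sigma .
\]
Let $d\to\infty$ using (ii) and \eqref{eq:tail}, and then $\delta\to0$ using \eqref{eq:lip}. With the continuous function $c(t):=\E_0h(t)-\Delta(t)$, \eqref{eq:rev} becomes
\[
 \Delta(s)+\Delta(t-s)-\Delta(t)=\vp\int_0^s\bigl(c(t-\sigma)-c(s-\sigma)\bigr)\dd\sigma .
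\]
Divide by $s$ and let $s\downarrow0$. Since $c(0)=0$, we get $2-2R(t)=\vp c(t)$. By \eqref{eq:limit}, this is \eqref{eq:self}.
\end{proof}

\section{Proof of Theorem~\ref{thm:static}}\label{sec:stat}

Consider a hard-sphere measure with an activity $z(x)\in[0,z]$. Put $\alpha_x(\eta)=z(x)\one_{\{\eta\cap\Ba(x)=\emptyset\}}$ and $\partial_xF=F(\eta\cup x)-F(\eta)$. The next lemma is the estimate of \cite{KKO}; we include its short proof.

\begin{lemma}\label{lem:gap}
Under the hypothesis of Theorem~\ref{thm:static}, for large $d$, $\ \Var F\le2\,\E\int\alpha_x(\partial_xF)^2\dd x$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ generate deaths at rate one and births at rate $\alpha_x$. It is bounded and reversible, with Dirichlet form $\mathcal E(F)=\E\int\alpha_x(\partial_xF)^2\dd x$. Its kernel consists of the constants, since deaths lead to the empty configuration. Let $\mathcal L^x$ be the same generator with births in $\Ba(x)$ suppressed; it is reversible for $\alpha_x\dd\PP$. Where $\alpha_x>0$,
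\[
 \partial_x\mathcal LF=-\partial_xF+\mathcal L^x\partial_xF-\int_{\Ba(x)}\alpha_y\,\partial_yF\dd y .
\]
Therefore
\[
 \E(\mathcal LF)^2=-\E\int\alpha_x\,\partial_xF\,\partial_x\mathcal LF\dd x
 \ge\mathcal E(F)+\E\iint_{|x-y|<1}\alpha_x\partial_xF\,\alpha_y\partial_yF\dd x\dd y .
\]
With $\nu=d/2$, the Fourier transform of $\one_{\Ba}$ is $V\Gamma(\nu+1)(2/|\xi|)^\nu J_\nu(|\xi|)$. The Bessel function $J_\nu$ is positive on $(0,\nu]$ and bounded by one in absolute value. So the transform is at least $-C\sqrt d\,V(2/e)^{d/2}$. Since $5/4<e/2$, the double integral is at least $-\frac12\mathcal E(F)$ for large $d$. The spectral gap is thus at least $\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
Fix $\Lambda$, and let $\E^s$ refer to activity $sz$ in $\Lambda$ and $z$ outside. Let $U=\{y\in\Lambda:\eta\cap\Ba(y)=\emptyset\}$, $Y=z|U|$ and $m(s)=\E^sY$. Differentiating the partition function gives
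\[
 -\log\PP(\eta\cap\Lambda=\emptyset)=\int_0^1m(s)\dd s,\qquad m(1)=\rho|\Lambda|,\qquad
 m'(s)=\frac1s\operatorname{Cov}^s\bigl(Y,|\eta\cap\Lambda|\bigr).
\]

\textbf{Step 1: concentration of the free volume.} Lemma~\ref{lem:gap} gives $\Var^s|\eta\cap\Lambda|\le2sm(s)$ and
\[
 \Var^sY\le2z^3\,\E^s\iint_{U\times U}|\Ba(y)\cap\Ba(y')|\dd y\dd y' .
\]
Split the integral at $|y-y'|^2=4/5$ and use \eqref{eq:lens}. Since $r^{d-1}(1-r^2/4)^{d/2}$ increases on $[0,1]$,
\[
 \Var^sY\le2zV\bigl(\tfrac45\bigr)^{d/2}\,\E^sY^2+2d\,(zV)^2\bigl(\tfrac45\bigr)^d\,m(s).
\]
Both coefficients are exponentially small because $\vp<\frac12\log\frac54$. Hence $\Var^sY\le2\eps\,m(m+1)$ with $\eps=e^{-cd}$, uniformly in $\Lambda$ and $s$.

\textbf{Step 2: integration.} By Cauchy--Schwarz, $|m'|\le2\sqrt{\eps/s}\,(1+m)^{3/2}$. So $(1+m)^{-1/2}$ varies by at most $2\sqrt\eps$ on $[0,1]$. If $m$ is bounded by a fixed power of $d$ at one point, its oscillation is therefore exponentially small.

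Take first $\Lambda=\Ba(0)$, for which $\int_0^1m=\log(z/\rho)$. Either $m(1)=\rho V\le1$, or $\int_0^1m\le\log(zV)=O(d)$. In both cases the preceding observation applies and gives $\log(zV)=\rho V+\log(\rho V)+o(1)$. Thus $\rho V/d\to\vp$. For $|\Lambda|\le d^nV$ we now have $m(1)\le d^{n+2}$, so $\int_0^1m-\rho|\Lambda|$ is exponentially small.
\end{proof}

\section{Proof of Corollary~\ref{cor:msz}}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:msz}]
\textbf{Step 1: the kernel.} The Laplace transform $\widehat R$ is a Stieltjes function, and hence so is $1/(p\widehat R(p))$ \cite[Chs.~6--7]{SSV}. The latter tends to one at infinity. It therefore equals $1+\widehat M$ for a locally integrable, completely monotone $M$. Thus $R+M*R=1$. Comparison with \eqref{eq:self} gives $\int_0^tM=\vp\E_0L(t)$. By \eqref{eq:apriori}, monotonicity and convexity, on bounded intervals
\begin{equation}\label{eq:M}
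 M(t)\le Ct^{-1/2},\qquad|M'(t)|\le Ct^{-3/2}.
\end{equation}

\textbf{Step 2: the equation.} Integrating $R+M*R=1$ gives $\Delta+M*\Delta=2t$. Apply $I+M*$ to the expression for $h-a$ in \eqref{eq:limit}. This gives \eqref{eq:gle} with $w+M*w$ in place of $2\beta+Z$. The double Laplace transform of \eqref{eq:cov} is
\[
 \frac{p^2\widehat\Delta(p)+q^2\widehat\Delta(q)}{pq(p+q)},\qquad p^2\widehat\Delta(p)=\frac2{1+\widehat M(p)} .
\]
Multiplying by $(1+\widehat M(p))(1+\widehat M(q))$ gives $(4+2\widehat M(p)+2\widehat M(q))/(pq(p+q))$. This is the transform of the covariance of $2\beta+Z$, which proves (i).

\textbf{Step 3: the trace.} By \eqref{eq:gle}, $h$ is the Skorokhod reflection of $2\beta+Y$, where $a=0$ and $Y=2t+Z-M*h$. We use the filtration generated by all of $Z$ and the past of $\beta$. By \eqref{eq:M}, $Z$ is H\"older of every order below $3/4$, and $M*h$ is H\"older of order $1/2$. So $h$ is H\"older of every order below $1/2$. Since $h(0)=0$, a second use of \eqref{eq:M} shows that $Y$ is H\"older of every order below $3/4$. These norms have all moments.

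Divide $[0,t]$ into steps of length $\tau$ with $\delta\asymp\tau^{0.6}$, and put $\eps=\tau^{0.49}$. On each step let $(\tilde h,2\tilde L)$ be the Skorokhod reflection of $h(t_k)+2(\beta-\beta(t_k))$. Call the step \emph{active} if $h(t_k)\le\eps$. Outside an event of probability smaller than any power of $\tau$, three facts hold.
\begin{itemize}
\item Inactive steps contribute nothing to $L$, to $\tilde L$, or to the time spent by $h$ or $\tilde h$ below $2\delta$.
\item On an active step, $h$ and $\tilde h$ differ by $O(\tau^{0.7})$, and so do the increments of $L$ and $\tilde L$.
\item If the step is active and $\beta(t_k+\eps^2)-\beta(t_k)\le-2\eps$, then $L(t_k+\eps^2)-L(t_k)\ge\eps$.
\end{itemize}
The Brownian event in the last item has a fixed positive probability and is independent of the past. Summing over $k$, the expected number of active steps is at most $C\eps/\tau=C\tau^{-0.51}$.

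For $\delta'\le2\delta$, apply It\^o's formula to $\tilde h$ and a primitive of $(1-x/\delta')_+$. On each active step, the conditional means of $\delta'^{-1}\int\one_{\{\tilde h<\delta'\}}\dd s$ and of the increment of $\tilde L$ differ by $O(\delta)$. Take $\delta'=\delta\pm C\tau^{0.7}$ to bound $\one_{\{h<\delta\}}$ from both sides, and sum over the steps. This gives
\[
 \frac1\delta\int_0^t\PP_0(h(s)<\delta)\dd s=\E_0L(t)+O(\tau^{0.09}),
\]
which proves (ii).
\end{proof}

\section{Conclusion}

In a high-dimensional hard-sphere liquid, the collision local times act on a single gap as a Gaussian noise and a retarded friction. Both are determined by the boundary density of that gap. The soft-to-hard estimate is uniform in the dimension because the contact formula controls the pressure, and the pressure is the only cost of nonconvexity in \eqref{eq:mono}.

The results concern equilibrium dynamics on finite time intervals. We have not treated the long-time diffusion coefficient, Newtonian hard spheres, or Assumption~\ref{ass} at the densities where \cite{MKZ} predicts a glass transition.

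\end{document}
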